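\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\renewcommand{\H}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1}:}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Isoperimetric clusters have linearly many cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

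\begin{abstract}
The chambers of an isoperimetric cluster, and its exterior, are conjectured to be connected. We show that the number of components predicted by this conjecture is correct up to a dimensional factor. Whatever the prescribed volumes, a minimizing cluster of $N$ chambers in $\R^n$ has at most $C(n)N$ components and at most $C(n)N$ pairs of adjacent components. In $\R^3$ it has at most $CN$ tetrahedral points. The proof compares dry clusters with wet ones: a minimizing dry cluster also minimizes an energy in which a liquid phase is allowed and the volume constraints are replaced by a penalty, with constants independent of $N$. The same comparison gives regularity estimates that are uniform in the number of chambers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
When soap film encloses several given volumes of air with least area, one expects each volume to occupy a single bubble. The mathematical model does not impose this, and in principle it could be cheaper to break a volume into many pieces. This paper is about how many pieces there can be.

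Let $n\ge2$. An {\bf $N$-cluster} is a family $\E=\{\E(h)\}_{h=1}^N$ of essentially disjoint sets in $\R^n$ with finite volume and finite perimeter. These sets are its {\bf chambers}, and the complement of their union is its {\bf exterior} $\E(0)$. The {\bf isoperimetric problem for clusters} is
\begin{equation}\label{problem}
\psi(v)=\inf\Big\{P(\E):|\E(h)|=v_h\text{ for }1\le h\le N\Big\},\qquad P(\E)=\frac12\sum_{h=0}^NP(\E(h)),
\end{equation}
where $v\in(0,\infty)^N$. By Almgren's theorem (\cite{Alm}, see also \cite[Theorems 29.1 and 30.1]{Mag}), minimizers exist and are bounded. Moreover, for a minimizer the sets $\E(0),\dots,\E(N)$ can be taken open, and the complement $\Sigma$ of their union satisfies $\H^{n-1}(\Sigma)=P(\E)$. Away from a closed $\H^{n-1}$-null set, $\Sigma$ is locally a smooth hypersurface of constant mean curvature that separates two different sets $\E(h)$, $\E(k)$. We call such points of $\Sigma$ {\bf regular}.

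A {\bf cell} of a minimizer is a connected component of $\R^n\setminus\Sigma$. Thus the cells are the components of the chambers and of the exterior. Two cells are {\bf adjacent} if they lie on the two sides of a regular point.

It is a long-standing conjecture that there are exactly $N+1$ cells, see \cite{SM}. This is known in cases where the minimizers are essentially classified, such as double bubbles \cite{HMRR,Rei}, planar triple bubbles \cite{Wic}, four equal areas in the plane \cite{PT}, and $N\le n$ \cite{MN}. For double bubbles, a key step was Hutchings' bound on the number of cells, which does not depend on the volumes \cite{Hut}. It relies on rotational symmetry and on the concavity of $\psi$, and neither is available for large $N$. In the plane, stability limits the number of convex cells \cite{MW}, and for equal areas most chambers are connected and nearly hexagonal \cite{CDM}. For general $N$ we know of no bound on the number of cells that is independent of $v$. When $n\ge3$ we know of no bound linear in $N$, even for equal volumes.

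There are two difficulties. A small cell can be removed by giving it to a neighbor, but the volumes must then be restored, and the constants in Almgren's volume-fixing variations depend on the minimizer in an uncontrolled way. Also, the area saved is only the area shared with one neighbor, and a cell may have very many neighbors.

We take our approach from Wellington's theory of wet clusters \cite{Wel}, which builds on the capillarity model of King, Maggi and Stuvard \cite{KMS}. There a cluster contains a liquid phase, and the relaxed energy is the sum of the perimeters of the air chambers and the exterior. Any part of a chamber can then be handed to the liquid with no reference to its neighbors. This is what makes each chamber an almost minimizer of perimeter in \cite{Wel}. We bring the same operation into the dry problem \eqref{problem}, by showing that dry minimizers can be compared with wet clusters.

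\subsection{Main results}
A {\bf wet $N$-cluster} is a pair $(\F,L)$, where $\F(1),\dots,\F(N)$ and the {\bf liquid} $L$ are essentially disjoint sets of finite volume and finite perimeter. Its exterior $\F(0)$ is the complement of all of them. For $0\le\tau\le\frac12$ we set
\begin{equation}\label{wet energy}
P_\tau(\F,L)=\frac12\sum_{h=0}^NP(\F(h))+\Big(\frac12-\tau\Big)P(L).
\end{equation}
Films between two sets $\F(h)$, $\F(k)$ are counted with weight $1$, and the surface of the liquid with weight $1-\tau$. For $\tau=\frac12$ this is half of the relaxed wet perimeter of \cite{Wel}. We write $\beta=n\om_n^{1/n}$ for the isoperimetric constant.

\begin{theorem}\label{thm wet}
There are $\tau\in(0,\frac12)$ and $\Lambda>0$, depending only on $n$, with the following property. For every $N\ge1$, $v\in(0,\infty)^N$, $r>0$, and every bounded wet $N$-cluster $(\F,L)$,
\begin{equation}\label{main inequality}
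\psi(v)\le P_\tau(\F,L)+\frac\Lambda r\Big(|L|+\sum_{h=1}^N\big||\F(h)|-v_h\big|\Big)+\beta\sum_{v_h<r^n}v_h^{\frac{n-1}n}.
\end{equation}
\end{theorem}

If $r^n\le\min_hv_h$, the last sum is empty. With $L=\emptyset$, the theorem is then a volume-fixing lemma whose constant depends only on $n$ and on the smallest volume. For larger $r$, the last sum measures the effect of the chambers that are small at scale $r$. Divided by $r^{n-1}$, it is summable over dyadic scales, with a total of order $N$. This leads to our main result.

\begin{theorem}\label{thm cells}
For every $N\ge1$ and $v\in(0,\infty)^N$, a minimizer of \eqref{problem} has at most $C(n)N$ cells and at most $C(n)N$ pairs of adjacent cells.
\end{theorem}

Both bounds have the optimal order in $N$. The second shows that the average number of neighbors of a cell is bounded by a dimensional constant. In the plane $\Sigma$ is a trivalent graph, so Euler's formula also bounds the number of its arcs and junctions by $CN$.

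In $\R^3$, Taylor \cite{Tay} showed that $\Sigma$ consists of smooth faces, meeting in threes along curves, which meet in fours at {\bf vertices}. At a vertex the tangent cone is the cone over the edges of a regular tetrahedron.

\begin{theorem}\label{thm vertices}
If $n=3$, then for every $N\ge1$ and $v\in(0,\infty)^N$, a minimizer of \eqref{problem} has at most $CN$ vertices, where $C$ is an absolute constant.
\end{theorem}

Finally, we obtain estimates on individual chambers that do not deteriorate as $N\to\infty$.

\begin{theorem}\label{thm uniform}
Let $\E$ be a minimizer of \eqref{problem}, and let $r>0$ satisfy $v_h\ge r^n$ for all $h$. With constants $c,C>0$ depending only on $n$, the following hold:

\medskip
\noindent{\bf (i):} $|\psi(v)-\psi(w)|\le Cr^{-1}\sum_h|v_h-w_h|$ for all $w\in[r^n,\infty)^N$;

\medskip
\noindent{\bf (ii):} the mean curvature of $\Sigma$ at regular points is at most $C/r$ in absolute value;

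\medskip
\noindent{\bf (iii):} $|U\cap B_\rho(x)|\ge c\rho^n$ for every cell $U$, every $x\in U$ and every $\rho\le r$;

\medskip
\noindent{\bf (iv):} for $1\le h\le N$, at most $Cv_h/r^n$ cells are contained in $\E(h)$ or touch it, and each cell of $\E(h)$ has diameter at most $Cv_h/r^{n-1}$.
\end{theorem}

For unit volumes, therefore, the number of pieces of a chamber, their diameters, the curvatures of their faces and the number of their neighbors are all bounded in terms of $n$ alone.

\begin{remark}
We do not prove the connectedness conjecture itself. The constants come from a compactness argument and are not explicit. Theorem \ref{thm wet} fails for the value $\tau=\frac12$ of \cite{Wel}. Indeed, in the plane, replacing a triple junction by an equilateral triangle of liquid with circumradius $s$ changes $P_\tau$ by $3s(\sqrt3(1-\tau)-1)+O(s^2)$.
\end{remark}

\section{Partitions and competitors}\label{sec tools}
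This section has three parts. In the first we prove a compactness lemma for partitions with an unbounded number of phases. In the second we show that minimal partitions are locally finite. In the third we construct a competitor that moves a given volume from one phase to another.

The first two parts adapt known arguments. Elimination lemmas go back to \cite{Alm,CT,Whi,Leo}, and the local finiteness of optimal partitions is due to Massari and Tamanini \cite{MT}. We give proofs because we need to allow a liquid phase. Throughout the paper, $c$ and $C$ denote positive constants depending only on $n$, unless another dependence is indicated.

\subsection{Compactness tools}
A {\bf partition} of an open set $\Omega$ is a finite or countable family $\F=\{F_j\}$ of measurable sets, called phases, which partitions $\Omega$ up to a null set and for which
\[
P(\F;A)=\frac12\sum_jP(F_j;A)
\]
is finite when $A\subset\subset\Omega$. The measure $P(\F;\cdot)$ is the restriction of $\H^{n-1}$ to the union of the interfaces $\pa^*F_i\cap\pa^*F_j$, $i\ne j$, see \cite[Theorem 4.17]{AFP}. One phase may be designated as the liquid $L$, and the others are called {\bf dry}. If none is designated, we put $L=\emptyset$.

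A {\bf competitor} for $\F$ in a ball $B$ is a partition $\G$ with the same index set, which agrees with $\F$ outside a compact subset of $B$, and whose liquid is contained in $L$. We write $\{\F\ne\G\}$ for the set of points that change phase, and we put
\[
D(\F;B)=\sup\big\{P(\F;B)-P(\G;B):\G\text{ is a competitor in }B\big\}.
\]
A {\bf minimal partition} is a partition of $\R^n$ into dry phases of positive measure such that $D(\F;B)=0$ for every ball $B$.

\begin{lemma}\label{lem compact}
Let $\F^k$ be partitions of $B_{R_k}$ with liquids $L^k$, where $R_k\to\infty$. Suppose that $D(\F^k;B_R)\to0$ and $|L^k\cap B_R|\to0$ for every $R$. Then, after passing to a subsequence and relabeling the dry phases, $\F^k$ converges in $L^1_{\rm loc}$ to a minimal partition $\F$, and the measures $P(\F^k;\cdot)$ converge weakly-star to $P(\F;\cdot)$.
\end{lemma}

\begin{proof}
Giving $B_R$ to one dry phase shows that $P(\F^k;B_R)\le n\om_nR^{n-1}+1$ for large $k$. Number the dry phases $F^k_1,F^k_2,\dots$ so that $\int_{F_j^k}e^{-|x|}\,dx$ is nonincreasing in $j$, and set $F^k_j=\emptyset$ if there are fewer than $j$ of them. Then $|F_j^k\cap B_R|\le C_R/j$. For large $M$, the relative isoperimetric inequality gives
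\[
\sum_{j>M}|F_j^k\cap B_R|\le C_RM^{-1/n}\sum_{j>M}P(F_j^k;B_R)\le C_RM^{-1/n}.
\]
By compactness for sets of finite perimeter and a diagonal argument, we may therefore assume that $\sum_j|(F_j^k\Delta F_j)\cap B_R|\to0$ for every $R$, where $\F=\{F_j\}$ partitions $\R^n$. We discard the phases of $\F$ that are null. By lower semicontinuity,
\begin{equation}\label{lsc}
P(\F;A)\le\liminf_kP(\F^k;A)\qquad\text{for every bounded open set }A.
\end{equation}

Let $\G$ be a competitor for $\F$ in $B_R$, and let $0<\e<1$. Choose $M_k\to\infty$ so slowly that every label $j\le M_k$ of $\F$ is a label of $\F^k$. Let $\G^k$ be obtained from $\G$ by merging the phases with labels $j>M_k$ into the first phase. This does not increase the perimeter, and $|\{\G^k\ne\F^k\}\cap B_{R+1}\setminus B_R|\to0$. By the coarea formula there are $\rho_k\in(R,R+\e)$ such that neither partition has interface area on $\pa B_{\rho_k}$, and their traces on this sphere differ on a set whose $\H^{n-1}$-measure tends to zero. Using $\G^k$ inside $B_{\rho_k}$ and $\F^k$ outside, we find
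\[
P(\F^k;B_R)\le P(\G;B_{R+\e})+D(\F^k;B_{R+1})+o(1).
\]
Hence $\limsup_kP(\F^k;B_R)\le P(\G;\overline{B_R})$. We apply this with radii $R$ such that $P(\F;\pa B_R)=0$. Together with \eqref{lsc}, it shows that $\F$ is minimal. The choice $\G=\F$ gives the convergence of the measures.
\end{proof}

The interfaces of a minimal partition form a stationary varifold. By the monotonicity formula \cite[\S17]{Sim}, the density ratio
\[
\Theta(\F,x,r)=\frac{P(\F;B_r(x))}{\om_{n-1}r^{n-1}}
\]
is nondecreasing in $r$. If it is constant, then $y-x$ is tangent to the interfaces at almost every point $y$ of them, so every phase is a cone with vertex $x$. The ratio is bounded by $n\om_n/\om_{n-1}$. Lemma \ref{lem compact} thus shows that blow-ups and blow-downs of a minimal partition exist along subsequences and are minimal cones.

\subsection{Elimination and local finiteness}

\begin{lemma}\label{lem elimination}
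For every $M\ge1$ there is $\eta=\eta(n,M)>0$ with the following property. Let $0\le\tau\le\frac1{2M}$, and let $\F$ be a partition of $B_1$ such that
\begin{equation}\label{almost minimal}
P(\F;B_\rho)\le P(\G;B_\rho)+\tau P(L;B_\rho)+|\{\F\ne\G\}|
\end{equation}
for every $\rho<1$ and every competitor $\G$ in $B_\rho$. If $G$ is the complement in $B_1$ of the union of $M$ dry phases, and $|G|\le\eta$, then $|G\cap B_{1/2}|=0$.
\end{lemma}

\begin{proof}
Let $m(\rho)=|G\cap B_\rho|$. For almost every $\rho$, the sphere $\pa B_\rho$ carries no interface area and $m'(\rho)=\H^{n-1}(G^{(1)}\cap\pa B_\rho)$. Fix such a $\rho$, and let $Y$ be the area in $B_\rho$ of the interfaces between phases contained in $G$. Since $L\subset G$, we have $P(L;B_\rho)\le Y+P(G;B_\rho)$.

One of the $M$ phases shares area at least $P(G;B_\rho)/M$ with $G$ inside $B_\rho$. We give $G\cap B_\rho$ to that phase and use \eqref{almost minimal} in $B_{\rho'}$, with $\rho'\downarrow\rho$. This yields
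\[
Y+\frac{P(G;B_\rho)}M\le m'(\rho)+\tau\big(Y+P(G;B_\rho)\big)+m(\rho),
\]
so that $P(G;B_\rho)\le2M(m'+m)$. By the isoperimetric inequality,
\[
\beta m^{\frac{n-1}n}\le P(G;B_\rho)+m'\le3Mm'+2Mm.
\]
If $2M\eta^{1/n}\le\beta/2$, then $(m^{1/n})'\ge\beta/(6nM)$ almost everywhere on $\{m>0\}$. So $m(\frac12)>0$ would imply $\eta^{1/n}\ge\beta/(12nM)$, which is false for small $\eta$.
\end{proof}

\begin{lemma}\label{lem finite}
Every compact set is covered, up to a null set, by finitely many phases of a given minimal partition.
\end{lemma}

\begin{proof}
Suppose that some blow-up of a minimal partition $\F$ at $x$ has finitely many phases. Applying Lemma \ref{lem elimination} with $\tau=0$ to the rescalings of $\F$, we see that finitely many phases cover a neighborhood of $x$. It therefore suffices to show that every minimal cone has finitely many phases.

We prove this for cones with vertex $0$ that are invariant under translations along a subspace $V$, by descending induction on $\dim V$. If $\dim V\ge n-1$ there are at most two phases. Otherwise, let $x$ be a unit vector in $V^\perp$. A blow-up of the cone at $x$ is a minimal cone that is invariant along $V\oplus\R x$, so it has finitely many phases. Hence finitely many phases cover a neighborhood of $x$. By compactness, finitely many cover a neighborhood of the unit sphere of $V^\perp$. By invariance under dilations and under $V$, they cover $\R^n$ up to a null set.
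\end{proof}

\subsection{Transfer competitors}
We will work on a flat torus $\T=\R^n/\ell\Z^n$, where there is no loss of volume at infinity.

\begin{lemma}\label{lem transfer}
Let $A$ be a phase of a partition of $\T$, and let $0<t\le|A|$. Then a subset of $A$ of volume $t$ can be moved to any other phase while increasing the perimeter of the partition by at most $Ct^{\frac{n-1}n}$.
\end{lemma}

\begin{proof}
Moving $A\cap S$ creates new interfaces only in $A^{(1)}\cap\pa^*S$. So we need a set $S$ with $|A\cap S|=t$ and $\H^{n-1}(A^{(1)}\cap\pa^*S)\le Ct^{\frac{n-1}n}$.

Choose $s\in[t^{1/n},2t^{1/n}]$ with $\ell/s$ an integer. By Fubini's theorem, some grid of cubes $Q$ of side $s$ satisfies
\[
\sum_Q\H^{n-1}(A^{(1)}\cap\pa Q)\le\frac{2n}s|A|.
\]
List the cubes with $|A\cap Q|>0$ in increasing order of $\H^{n-1}(A^{(1)}\cap\pa Q)/|A\cap Q|$. For each initial segment of this list, the sum of the numerators is at most $2n/s$ times the sum of the denominators. Take the shortest initial segment that contains a volume at least $t$ of $A$. This volume is at most $t+s^n$. Trim the last cube by a hyperplane parallel to a face so that the volume becomes exactly $t$. The resulting set $S$ satisfies $\H^{n-1}(A^{(1)}\cap\pa^*S)\le2n(t+s^n)/s+s^{n-1}$.
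\end{proof}

\section{Comparison with wet clusters}
In this section we prove Theorem \ref{thm wet}. We minimize a penalized wet energy and show that its minimizers are dry and have the prescribed volumes. Exact penalization of a volume constraint is a familiar device, see for instance \cite{EF}. The point here is that the constants must not depend on the number of constraints.

In step one we set up the problem on a torus. In step two we show that minimizers contain no liquid. In step three we construct a vector field that dilates one chamber and nearly preserves the volumes of the others. In step four we use it to show that the volumes are correct. In step five we return to $\R^n$.

\begin{proof}[Proof of Theorem \ref{thm wet}]
\leavevmode

\step{one} Let $\ell\ge4$, $0<\tau<\frac12$ and $\lambda\ge1$, and write $|v|=\sum_hv_h$. Among wet $N$-clusters in $\T=\R^n/\ell\Z^n$ we minimize
\[
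\W(\F,L)=P_\tau(\F,L)+\lambda|L|+\sum_{h=1}^N\big||\F(h)|-v_h\big|.
\]
A minimizer exists, because the perimeters in \eqref{wet energy} have positive coefficients and $\T$ is compact. Comparison with the empty cluster gives $\W(\F,L)\le|v|$, so
\begin{equation}\label{total volume}
\sum_{h=1}^N|\F(h)|\le2|v|.
\end{equation}

We regard a minimizer as a partition $\F$ with dry phases $\F(0),\dots,\F(N)$ and liquid $L$. Then $P_\tau(\F,L)=P(\F;\T)-\tau P(L)$. If $\G$ is a competitor in a ball $B$ of radius at most $1$, minimality gives
\begin{equation}\label{local minimality}
P(\F;B)\le P(\G;B)+\tau P(L;B)+2|\{\F\ne\G\}|.
\end{equation}
Giving a whole ball of radius $\rho\le1$ to the exterior, and using $P(L;\cdot)\le P(\F;\cdot)$, we also get
\begin{equation}\label{area bound}
\tfrac12P(\F;B_\rho(x))+\lambda|L\cap B_\rho(x)|\le n\om_n\rho^{n-1}+\om_n\rho^n\le C\rho^{n-1}.
\end{equation}

\step{two} We show that $\tau$ and $\lambda$ can be chosen, depending only on $n$, so that $|L|=0$ for every minimizer, whatever $N$, $v$ and $\ell$ are.

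Otherwise, for each $k\ge3$ there is a minimizer with $\tau=1/k$, $\lambda=k^2$ and liquid of positive volume. Dilate it by the factor $k$ about a point where the liquid has density one. This gives a partition $\F^k$ of $B_k$, with liquid $L^k$. By \eqref{local minimality},
\begin{equation}\label{rescaled}
P(\F^k;B_R)\le P(\G;B_R)+\frac1kP(L^k;B_R)+\frac2k|\{\F^k\ne\G\}|
\end{equation}
for $R\le k$ and all competitors $\G$ in $B_R$. By \eqref{area bound}, $P(\F^k;B_R)\le CR^{n-1}$ and $|L^k\cap B_R|\le CR^{n-1}/k$. In particular $D(\F^k;B_R)\to0$ for every $R$.

By Lemma \ref{lem compact}, a subsequence converges to a minimal partition. By Lemma \ref{lem finite}, a finite number $M$ of its phases cover $B_1$. For large $k$, the corresponding dry phases of $\F^k$ cover $B_1$ except for a set of volume at most $\eta(n,M)$, and $k\ge2M$. Lemma \ref{lem elimination} and \eqref{rescaled} give $|L^k\cap B_{1/2}|=0$. This is impossible, since $L^k$ has density one at the origin.

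From now on $\tau$ and $\lambda$ are fixed in this way.

\step{three} Assume that $v_j\ge V$ for all $j$, where $V=V(n)$ will be chosen large, and that $\ell^n\ge40|v|$. Let $\F$ be a minimizer. It has no liquid, and we write $P(\F)$ for its perimeter. Fix $h\in\{1,\dots,N\}$ and put $m=|\F(h)|$.

First, $m\ge v_h/2$. Otherwise we could move a volume $v_h/2$ from the exterior to $\F(h)$, which is possible by \eqref{total volume}. By Lemma \ref{lem transfer} this changes $\W$ by at most $Cv_h^{\frac{n-1}n}-v_h/2$, which is negative if $V$ is large.

Next, we turn the whole chamber $\F(h)$ into liquid. By \eqref{wet energy} this lowers $P_\tau$ by exactly $\tau P(\F(h))$, and it raises the other terms of $\W$ by at most $(\lambda+1)m$. Hence
\begin{equation}\label{melting a chamber}
P(\F(h))\le\frac{\lambda+1}\tau\,m.
\end{equation}
Let $s=\tau/(20(\lambda+1))$, and let $\phi$ be a standard mollifier supported in $B_s$. By \eqref{melting a chamber},
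\begin{equation}\label{mollification}
\|1_{\F(h)}*\phi-1_{\F(h)}\|_{L^1}\le sP(\F(h))\le\frac m{20}.
\end{equation}

Let $u$ solve $\Delta u=m^{-1}1_{\F(h)}-\ell^{-n}$ on $\T$, and set $X=\phi*\nabla u$. By Plancherel's theorem, $\int|\nabla^2u|^2\le1/m$. By Jensen's inequality, $|\nabla X|^2\le\phi*|\nabla^2u|^2$. Write $\mu=P(\F;\cdot)$, and note that $\phi*\mu\le C$ by \eqref{area bound}. It follows that
\begin{equation}\label{field bounds}
\|\nabla X\|_{L^\infty}^2+\int_\T|\nabla X|^2\,dx+\int_\T|\nabla X|^2\,d\mu\le\frac Cm.
\end{equation}
Since $\Div X=m^{-1}1_{\F(h)}*\phi-\ell^{-n}$, \eqref{mollification} and \eqref{total volume} give
\begin{equation}\label{fluxes}
\sum_{j=1}^N\Big|\int_{\F(j)}\Div X-\mathbf 1\{j=h\}\Big|\le\frac1{20}+\frac{2|v|}{\ell^n}\le\frac1{10}.
\end{equation}

For $|t|\le c\sqrt m$ we have $|t|\,\|\nabla X\|_{L^\infty}\le\frac12$, so ${\rm id}+tX$ is a diffeomorphism of $\T$. Let $\F_t$ be the image of $\F$. The Jacobian of this map is $1+t\Div X+O(t^2|\nabla X|^2)$. Its tangential Jacobian on the interfaces has the same expansion, with the tangential divergence in place of $\Div X$. Let $a$ be the integral of the tangential divergence of $X$ with respect to $\mu$. The area formula, \eqref{field bounds} and \eqref{fluxes} now give
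\begin{gather}
P(\F_t)\le P(\F)+at+\frac{Ct^2}m,\label{area expansion}\\
\sum_{j=1}^N\Big||\F_t(j)|-|\F(j)|-t\,\mathbf 1\{j=h\}\Big|\le\frac{|t|}{10}+\frac{Ct^2}m.\label{volume expansion}
\end{gather}

\step{four} We show that $m=v_h$ if $V$ is large. Suppose not, and let $\sigma\in\{-1,1\}$ be the sign of $v_h-m$.

For small $t$ of sign $\sigma$, \eqref{volume expansion} shows that passing from $\F$ to $\F_t$ lowers the volume penalty by at least $\frac9{10}|t|-O(t^2)$. By minimality and \eqref{area expansion},
\[
\sigma a\ge\frac9{10}.
\]
We now move in the opposite direction by a finite amount. Take $t=-\sigma K$, where $K=K(n)\ge1$ is chosen below, and where $V$ is so large that $K^2/m$ is small. By \eqref{area expansion},
\[
P(\F_t)\le P(\F)-\frac9{10}K+\frac{CK^2}m.
\]
By \eqref{volume expansion}, $|\F_t(h)|$ differs from $m$ by at most $2K$, and the exterior of $\F_t$ has volume at least $\ell^n-2|v|-2K\ge2K$. Using Lemma \ref{lem transfer}, we restore the volume of the $h$-th chamber to $m$ by an exchange with the exterior. This costs at most $CK^{\frac{n-1}n}$ in perimeter. By \eqref{volume expansion}, the penalty of the remaining chambers has increased by at most $K/10+CK^2/m$. Minimality of $\F$ therefore gives
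\[
0\le-\frac45K+CK^{\frac{n-1}n}+\frac{CK^2}m.
\]
Choose $K$ so that the second term is at most $K/4$. Since $m\ge V/2$, we can then choose $V$ so that the third is at most $K/4$. This is a contradiction.

\step{five} Suppose first that $v_h\ge V$ for all $h$, and let $(\F,L)$ be a bounded wet cluster in $\R^n$. For large $\ell$ it embeds in $\T$. By steps two and four, a minimizer $\F_\ell$ of $\W$ on $\T$ is dry and has volumes $v$, so $P(\F_\ell)\le\W(\F,L)$.

In each coordinate direction, choose a hyperplane that carries no interface area and meets the chambers of $\F_\ell$ in total area at most $|v|/\ell$. Cutting $\T$ open along these hyperplanes gives a cluster in $\R^n$ with volumes $v$ and perimeter at most $P(\F_\ell)+2n|v|/\ell$. Letting $\ell\to\infty$, we get $\psi(v)\le\W(\F,L)$.

Dilating by the factor $V^{1/n}/r$, we obtain \eqref{main inequality} with $\Lambda=\lambda V^{1/n}$ whenever $v_h\ge r^n$ for all $h$.

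In general, let $v'$ consist of the entries of $v$ that are at least $r^n$, with $\psi(v')=0$ if there are none. Adding disjoint balls to a minimizer for $v'$ shows that
\[
\psi(v)\le\psi(v')+\beta\sum_{v_h<r^n}v_h^{\frac{n-1}n}.
\]
Merging the chambers $\F(h)$ with $v_h<r^n$ into the exterior does not increase $P_\tau$. We apply the case already proved to $v'$ and to the merged cluster, and \eqref{main inequality} follows.
\end{proof}

\section{Counting cells}
This section contains the proof of Theorem \ref{thm cells}. We first show that, over all dyadic scales together, there are only $O(N)$ balls in which a minimizer can be improved by a definite amount once the volume constraints are dropped and liquid is allowed. We then assign such a ball to each pair of adjacent cells.

Let $\E$ be a minimizer of \eqref{problem}, and let $\tau$ and $\Lambda$ be as in Theorem \ref{thm wet}. We define
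\[
\delta(x,r)=r^{1-n}\sup\big\{P(\E)-P_\tau(\F,L)\big\},
\]
where the supremum is over wet $N$-clusters that agree with $(\E,\emptyset)$ outside a compact subset of $B_r(x)$. For each of these,
\begin{equation}\label{volume change}
|L|+\sum_{h=1}^N\big||\F(h)|-v_h\big|\le2\om_nr^n.
\end{equation}
Hence \eqref{main inequality} gives
\begin{equation}\label{small scales}
\delta(x,\rho)\le2\om_n\Lambda\,\frac\rho r\qquad\text{for all }\rho>0,\text{ if }r^n\le\min_hv_h.
\end{equation}
Let $b(r,\e)$ be the supremum of the number of pairwise disjoint balls $B_r(x)$ with $\delta(x,r)>\e$.

\begin{lemma}\label{lem balls}
For every $\e>0$ we have $\sum_{j\in\Z}b(2^j,\e)\le C(n,\e)N$.
\end{lemma}

\begin{proof}
Take $b$ disjoint balls of radius $r$ with $\delta(x,r)>\e$. Modifying $\E$ in all of them at once gives a bounded wet cluster with $P_\tau(\F,L)\le P(\E)-b\e r^{n-1}$. Let $K=4\om_n\Lambda/\e$, and apply \eqref{main inequality} with $Kr$ in place of $r$. Using \eqref{volume change} in each ball, we get
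\[
b\e r^{n-1}\le\frac\Lambda{Kr}\,2b\om_nr^n+\beta\sum_{v_h<(Kr)^n}v_h^{\frac{n-1}n}.
\]
The first term on the right is half of the left side. Therefore
\[
\sum_{j\in\Z}b(2^j,\e)\le\frac{2\beta}\e\sum_{h=1}^N\ \sum_{j:\,2^jK>v_h^{1/n}}\Big(\frac{v_h^{1/n}}{2^j}\Big)^{n-1}\le\frac{4\beta K^{n-1}}\e\,N.\qedhere
\]
\end{proof}

The next lemma turns part of a cell into liquid. It uses no information about the neighbors of that cell. We fix $\theta=\theta(n)\in(0,\om_n/2)$ with $\theta^{1/n}\le2^{-n-1}\tau\beta$.

\begin{lemma}\label{lem melting}
Let $U$ be a cell, $x\in\R^n$ and $r>0$. If
\[
|U\cap B_{r/2}(x)|\ge\theta(r/2)^n\qquad\text{and}\qquad|U\cap B_r(x)|<\theta r^n,
\]
then $\delta(x,r)>\theta$.
\end{lemma}

\begin{proof}
Let $U\subset\E(h)$, where $0\le h\le N$. Since $\pa U\subset\Sigma$, the set $U$ has finite perimeter. Each regular point of $\pa\E(h)$ lies on the boundary of exactly one cell of $\E(h)$, so
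\[
P(\E(h))=P(U)+P(\E(h)\setminus U).
\]
Choose $\rho\in(r/2,r)$ such that $\H^{n-1}(\Sigma\cap\pa B_\rho(x))=0$ and
\[
A:=\H^{n-1}(U\cap\pa B_\rho(x))\le2\theta r^{n-1}.
\]
This is possible by the coarea formula. Let $L=U\cap B_\rho(x)$ and $\F(h)=\E(h)\setminus L$, and leave the other sets unchanged. Then
\[
P(L)=P(U;B_\rho(x))+A,\qquad P(\F(h))\le P(\E(h))-P(U;B_\rho(x))+A.
\]
By \eqref{wet energy} and the isoperimetric inequality,
\[
P(\E)-P_\tau(\F,L)\ge\tau P(L)-A\ge\big(2^{1-n}\tau\beta\,\theta^{\frac{n-1}n}-2\theta\big)r^{n-1}\ge2\theta r^{n-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cells}]
For each pair $\{U,U'\}$ of adjacent cells, choose a regular point $x$ between them. Both cells have density $\frac12$ at $x$, and at least one of them is bounded. Hence there is a smallest $j\in\Z$ such that $r=2^j$ satisfies
\[
\min\big\{|U\cap B_r(x)|,|U'\cap B_r(x)|\big\}<\theta r^n.
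\]
We call $j$ the scale of the pair. Both cells occupy a volume at least $\theta(r/2)^n$ in $B_{r/2}(x)$, and $\delta(x,r)>\theta$ by Lemma \ref{lem melting}.

Fix $j$ and put $r=2^j$. Among the balls $B_r(x)$ attached to pairs of scale $j$, take a maximal disjoint family. It has at most $b(r,\theta)$ members. Every pair of scale $j$ has its point $x$ within distance $2r$ of the center $y$ of one of these balls. Both cells of the pair then occupy a volume at least $\theta(r/2)^n$ in $B_{3r}(y)$. For a given $y$, at most $6^n\om_n/\theta$ cells have this property.

Thus there are at most $(6^n\om_n/\theta)^2\,b(2^j,\theta)$ pairs of scale $j$. By Lemma \ref{lem balls}, there are at most $CN$ adjacent pairs in all. Every cell has positive perimeter, so its boundary contains a regular point and it belongs to an adjacent pair. This bounds the number of cells as well.
\end{proof}

\section{Counting vertices}
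In this section $n=3$, and we prove Theorem \ref{thm vertices}. The idea is that a vertex remains visible at increasing scales until it reaches a ball counted by Lemma \ref{lem balls}, and that two vertices cannot be visible together.

We use Taylor's classification. If a minimal partition of $\R^3$ consists of finitely many cones, then the closure of its interfaces is a minimal set in the sense of Almgren, see \cite{Alm} and \cite{LM}. By \cite{Tay}, it is empty, a plane, three half-planes meeting at $120^\circ$, or the tetrahedral cone. The corresponding densities are
\[
0,\qquad1,\qquad\frac32,\qquad\Theta_T=\frac3\pi\arccos\Big(-\frac13\Big)>\frac32.
\]
By Lemma \ref{lem finite}, this applies to all blow-ups and blow-downs of minimal partitions. The vertices of a minimizer $\E$ are the points $x$ with $\lim_{r\to0}\Theta(\E,x,r)=\Theta_T$.

\begin{lemma}\label{lem rigid}
If a minimal partition $\F$ of $\R^3$ satisfies $\lim_{r\to0}\Theta(\F,x,r)>\frac32$, then it is a tetrahedral cone with vertex $x$.
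\end{lemma}

\begin{proof}
The limit as $r\to0$ must be $\Theta_T$, and the limit as $r\to\infty$ is at most $\Theta_T$. The monotone function $\Theta(\F,x,\cdot)$ is therefore constant, so $\F$ is a cone with vertex $x$ and density $\Theta_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm vertices}]
Fix $\Theta_1\in(\frac32,\Theta_T)$. For $\e\in(0,1)$ and a vertex $x$ of a minimizer $\E$, set
\[
\rho_\e(x)=\inf\{r>0:\delta(x,r)>\e\}.
\]
This is positive by \eqref{small scales}. Regarding $\E$ as a partition with no liquid, we have $D(\E;B_r(x))\le\delta(x,r)r^2$.

\step{one} We show that if $\e$ is smaller than an absolute constant, then
\begin{equation}\label{persistence}
\Theta(\E,x,r)>\Theta_1\qquad\text{for every vertex $x$ and every }r<\e\rho_\e(x).
\end{equation}
Otherwise there are $\e_k\to0$, minimizers $\E_k$ and vertices $x_k$ such that
\[
s_k:=\inf\{r>0:\Theta(\E_k,x_k,r)\le\Theta_1\}
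\]
satisfies $0<s_k<\e_k\rho_{\e_k}(x_k)$. The partitions $\F^k=(\E_k-x_k)/s_k$ satisfy $D(\F^k;B_R)\le\e_kR^2$ for $R\le1/\e_k$. By Lemma \ref{lem compact}, a subsequence converges to a minimal partition whose density at $0$ is at least $\Theta_1$. By Lemma \ref{lem rigid} the limit is a tetrahedral cone with vertex $0$. The convergence of the measures then gives $\Theta(\F^k,0,r)\to\Theta_T$ uniformly for $r\in[1,2]$. This contradicts the definition of $s_k$.

Since $\Theta(\E,x,r)\to0$ as $r\to\infty$, \eqref{persistence} also shows that $\rho_\e(x)<\infty$.

\step{two} We show that if $\e$ is smaller than an absolute constant, then distinct vertices $x,y$ satisfy
\begin{equation}\label{separation}
|x-y|\ge\e\min\{\rho_\e(x),\rho_\e(y)\}.
\end{equation}
Otherwise we find counterexamples $x_k,y_k$ with $\e_k\to0$, and we rescale about $x_k$ so that $|x_k-y_k|=1$. By Lemma \ref{lem compact} and \eqref{persistence}, a subsequence converges to a minimal partition with density at least $\Theta_1$ at two different points. By Lemma \ref{lem rigid}, it is a tetrahedral cone with two different vertices, which is impossible.

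\step{three} Fix $\e$ for which both steps apply, and consider the vertices with $2^j\le\rho_\e(x)<2^{j+1}$. For each of them there is $r\in[2^j,2^{j+1})$ with $\delta(x,r)>\e$, and hence $\delta(x,2^{j+1})>\e/4$. A maximal disjoint family of the balls $B_{2^{j+1}}(x)$ has at most $b(2^{j+1},\e/4)$ members. Each of the vertices under consideration lies within distance $2^{j+2}$ of one of their centers. By \eqref{separation} these vertices are at mutual distance at least $\e2^j$, so there are at most $C\e^{-3}\,b(2^{j+1},\e/4)$ of them. Summing over $j$ with Lemma \ref{lem balls} completes the proof.
\end{proof}

\section{Uniform regularity}
It remains to prove Theorem \ref{thm uniform}. Here the last sum in \eqref{main inequality} is empty.

\begin{proof}[Proof of Theorem \ref{thm uniform}]
\leavevmode

\step{one} We prove (i) and (ii). Apply \eqref{main inequality} with $L=\emptyset$ and with $\F$ a minimizer for $w$. This gives $\psi(v)\le\psi(w)+\Lambda r^{-1}\sum_h|v_h-w_h|$, and exchanging $v$ and $w$ proves (i).

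Near a regular point, move $\Sigma$ in the normal direction by $t\varphi$, where $\varphi\ge0$ is a smooth function with small support. The area changes by $tH\int\varphi+O(t^2)$, where $H$ is the mean curvature. At most two volumes change, each by $\pm t\int\varphi+O(t^2)$. Using both signs of $t$ in \eqref{main inequality}, we get $|H|\le2\Lambda/r$.

\step{two} We prove (iii). Let $\rho_0=\min\{1,\theta/(2\om_n\Lambda)\}\,r$. By \eqref{small scales}, $\delta(x,\rho)\le\theta$ for all $\rho\le\rho_0$. If $x\in U$, then $|U\cap B_\rho(x)|\ge\theta\rho^n$ for all small $\rho$, because $U$ is open. By Lemma \ref{lem melting}, this inequality passes from $\rho/2$ to $\rho$ as long as $\rho\le\rho_0$. Hence
\begin{equation}\label{density}
|U\cap B_\rho(x)|\ge\theta\rho^n\qquad\text{for all }\rho\le\rho_0.
\end{equation}
Since $\rho_0/r$ depends only on $n$, this proves (iii).

\step{three} We prove (iv). Let $Z$ be a maximal subset of $\E(h)$ whose points are at mutual distance at least $2\rho_0$. By \eqref{density}, $\#Z\le v_h/(\theta\rho_0^n)$. The balls $B_{2\rho_0}(z)$, $z\in Z$, cover $\E(h)$, so a connected subset of $\E(h)$ has diameter at most $4\rho_0\,\#Z$.

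A cell whose closure meets the closure of $\E(h)$ contains a point within distance $3\rho_0$ of some $z\in Z$. By \eqref{density}, it occupies a volume at least $\theta\rho_0^n$ in $B_{4\rho_0}(z)$. There are therefore at most $(4^n\om_n/\theta)\,\#Z$ such cells.
\end{proof}

\end{document}
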